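\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AF}{\mathbb{A}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Eff}{\overline{\mathrm{Eff}}}
\newcommand{\Mov}{\overline{\mathrm{Mov}}}
\newcommand{\Spec}{\mathrm{Spec}\,}

\begin{document}
\title[Effective cones and non-unitary $B$-fields]
{Effective cones of Fano manifolds and quantum cohomology with non-unitary $B$-field}
\author{Claude}
\date{Autonomous unpublished manuscript}

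\begin{abstract}
We show that the pseudo-effective cone of a Fano manifold can be read off from its quantum cohomology with non-unitary $B$-field. Hence this cone is a symplectic deformation invariant of Fano manifolds. Each extremal ray of the dual cone contains an integral class whose anticanonical degree is at most the sum of the even Betti numbers.

We also prove that on any complex projective manifold the free rational curves compute the Fujita invariant, with an optimal error term. It follows that the movable cone of a Fano manifold is the closed cone spanned by free rational curves.
\end{abstract}

\maketitle

\section{Introduction}
This paper answers two questions about the cone of pseudo-effective divisors of a Fano manifold. One is whether the cone is determined by the underlying symplectic manifold. The other is whether it can be tested on rational curves, that is, whether a divisor of non-negative degree on every free rational curve is pseudo-effective. Both answers are positive in all dimensions.

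The search for the symplectic content of Mori theory was begun by Ruan \cite{R1}. Its basic result, due to Koll\'ar \cite{K2} and Ruan \cite{R2}, is that uniruledness is a symplectic deformation invariant. For the cones of a Fano manifold, Wi\'sniewski \cite{W} showed that the nef cone is constant in a holomorphic family of Fano manifolds, and de Fernex and Hacon \cite{dFH} showed the same for the pseudo-effective cone. These arguments use the family, which a symplectomorphism does not provide.

Boucksom, Demailly, P\u{a}un and Peternell \cite{BDPP} proved that the pseudo-effective cone is dual to the cone of movable curves. Their curves usually have large genus. That rational curves suffice on a Fano manifold is expected in the work of Batyrev \cite{B} and in the geometric form of Manin's conjecture \cite{LT}. The minimal model program reduces this to finding rational curves in the smooth loci of singular Fano varieties (see \cite{A}), a problem which is hard already for surfaces \cite{KM}. To our knowledge neither question has been answered in general, even when the second is asked only up to closure.

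Theorems \ref{thm:main} and \ref{thm:rays} use the non-unitary twist of Cho \cite{C}. He weights each holomorphic curve by $\exp\int B$, where $B$ is a closed \emph{complex} valued two form, so that the weights range over $\CC^*$ instead of the unit circle. On a toric Fano manifold with ray generators $v_j$, this freedom lets him realize any relation $\sum d_jv_j=0$ with all $d_j\neq0$ as a cancellation of quantum contributions. The relations with all $d_j>0$ fill exactly the interior of the movable cone. One may ask whether on any Fano manifold one can recover the cone by sending $B$ to infinity in real directions, which the unitary theory does not allow.

We show that this is the case. For each real $B$, the twisted quantum period singles out a positive eigenvalue $T(B)$ of quantum multiplication by $c_1$. Up to a bounded error, $\log T(B)$ is the support function of a slice of the movable cone (Theorem \ref{thm:main}). The symplectic invariance of the cone follows (Theorem \ref{thm:inv}). Since $T(B)$ is a root of a characteristic polynomial, we also obtain an explicit bound for the extremal rays (Theorem \ref{thm:rays}).

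The lower bound for $T(B)$ requires free rational curves in every direction of the cone. We need curves which are nearly optimal for an arbitrary polarization $L$ (compare \cite[Section 2.2]{C}, where a real $B$-field is viewed as a change of the symplectic class). Let $a(X,L)$ be the Fujita invariant and $n=\dim X$. We prove that for every $\ell>(n+1)/a(X,L)$ there is a free rational curve $R$ with
$$L\cdot R\leq \ell,\qquad -K_X\cdot R\geq a(X,L)\,\ell-(n+1)$$
(Theorem \ref{thm:free}). Here $X$ is any uniruled projective manifold, and the slope $a(X,L)$ is the one predicted by the Batyrev--Manin heuristics. The proof builds on the bend-and-break method of Mori \cite{M} and Miyaoka--Mori \cite{MM}. The closest earlier result is the optimal degree bound of Jovanovic, Lehmann and Riedl \cite{JLR}, which gives a rational curve with $L\cdot R\leq (n+1)/a(X,L)$ through a general point. The new step is to force each bubble to move in a large family. As a further application, the Fujita invariant is a symplectic invariant (Theorem \ref{thm:general}), which is a quantitative form of the theorem of Koll\'ar and Ruan.

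The idea of bounding point descendants from below by free curves, and of feeding the bound into the quantum differential equation, is taken from the proof of the generalized Mukai conjecture \cite{O}. We claim no novelty for the Fano case of Proposition \ref{prop:desc}. We prove it in full because we need it on other manifolds too. We stress that the cone spanned by free curves is identified only up to closure. Whether every extremal ray of the movable cone contains a free curve is not decided here.

\section{Quantum cohomology with a complex valued two form}
\subsection{Rational curves and Gromov--Witten invariants}
Throughout, $X$ is a connected complex projective manifold of dimension $n\geq1$, and $c_1=-K_X$. Curve classes are taken in $H_2(X;\ZZ)$ modulo torsion. A class is \emph{effective} if it is a sum, possibly empty, of classes of curves. We write $\Eff(X)$ for the closed cone of pseudo-effective divisor classes and $\Mov(X)$ for its dual, the movable cone. By \cite{BDPP}, a real divisor class is pseudo-effective if and only if it has non-negative degree on every irreducible curve which moves in a family covering $X$.

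A \emph{rational curve} is a non-constant morphism $R:\PP^1\to X$; multiple covers are allowed. It is \emph{free} if $R^*TX$ is globally generated. The class of a free curve is called a \emph{free class}. We use the following facts (\cite[II.3 and II.7.6]{K1}).
\begin{enumerate}
\item[(F1)] The rational curves of degree at most a given bound form a scheme of finite type. There is a non-empty Zariski open $U\subset X$ such that those among them which meet $U$ are free.
\item[(F2)] If $R$ is free, then $c_1(R)\geq2$, and the deformations of $R$ cover an open subset of $X$. In particular $[R]\in\Mov(X)$. The deformations of $R$ with $R(\infty)$ fixed are unobstructed and have dimension $c_1(R)$.
\item[(F3)] A sum of free classes is a free class.
\end{enumerate}

Let $(\phi*\phi')_\gamma$ be the contribution of the class $\gamma$ to the small quantum product, so that $(\phi*\phi')_0=\phi\cup\phi'$. For $\beta\neq0$ with $d=c_1(\beta)$, and $\phi\in H^{2k}(X;\CC)$, we consider the genus zero descendant invariants
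$$P_\beta=\langle\tau_{d-2}(pt)\rangle_{\beta},\qquad v_\beta(\phi)=\langle\tau_{d-k-1}(pt),\phi\rangle_{\beta}.$$
They are zero by convention if the subscript of $\tau$ is negative. We put $v_0(\phi)=\int_X pt\cup\phi$. The string equation gives $v_\beta(1)=P_\beta$. The quantum differential equation (\cite{G1}, \cite[Section 10.2]{CK}) states that for $D\in H^2(X;\CC)$,
\begin{equation}\label{qde}
(D\cdot\beta)\,v_\beta(\phi)=\sum_\gamma v_{\beta-\gamma}\big((D*\phi)_\gamma\big).
\end{equation}

A diffeomorphism $\Psi:X\to X'$ is a \emph{symplectic deformation equivalence} if the pull-back of a K\"ahler form of $X'$ is joined to a K\"ahler form of $X$ by a path of symplectic forms. Such a map preserves $c_1$. It also preserves the small quantum product, since algebraic and symplectic Gromov--Witten invariants agree \cite{S}.

\begin{lemma}\label{lem:inv}
Let $\Psi:X\to X'$ be a symplectic deformation equivalence which pulls back some ample class to an ample class $L$. Then $P_\beta(X)=P_{\Psi_*\beta}(X')$ for all $\beta\neq0$.
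\end{lemma}
\begin{proof}
Take $D=L$ in (\ref{qde}) and move the term $\gamma=0$ to the left. For $L\cdot\beta>0$, the operator $(L\cdot\beta)-L\cup$ is invertible, because $L\cup$ is nilpotent. Hence on both manifolds $v_\beta$ is determined from the quantum product by the same induction on $L\cdot\beta$.
\end{proof}

\subsection{The non-unitary case}
In this subsection $X$ is Fano. Then $H^2(X;\RR)$ is spanned by divisors, and there are finitely many effective classes of each anticanonical degree. Following \cite{C}, we let $B$ be any class in $H^2(X;\CC)$ and give the class $\gamma$ the weight $e^{B\cdot\gamma}$. The usual $B$-fields are those with $B$ purely imaginary. Twisted quantum multiplication by $c_1$ is the operator
$$A_B\,\phi=\sum_\gamma e^{B\cdot\gamma}(c_1*\phi)_\gamma$$
on $H^{even}(X;\CC)$. The sum is finite for degree reasons.

\begin{definition}
The twisted regularized quantum period of $X$ is
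$$G_B(t)=1+\sum_{\beta\neq0}c_1(\beta)!\,P_\beta\,e^{B\cdot\beta}\,t^{c_1(\beta)}.$$
We denote by $T(B)$ the reciprocal of its radius of convergence.
\end{definition}

\begin{lemma}\label{lem:ode}
The number $T(B)$ is finite. Moreover $G_B$ continues analytically along any path which starts near $0$ and avoids the zeros of $t\det(1-tA_B)$.
\end{lemma}
\begin{proof}
Let $\mu$ be the operator which acts on $H^{2k}$ by $k$. For $m\geq0$, define a linear functional $u_m$ on $H^{even}(X;\CC)$ by
$$u_m(\phi)=m!\sum_{c_1(\beta)=m+k}e^{B\cdot\beta}v_\beta(\phi),\qquad \phi\in H^{2k}.$$
Then $u_0=v_0$. The class $(c_1*\phi)_\gamma$ lies in $H^{2(k+1-c_1(\gamma))}$, so (\ref{qde}) with $D=c_1$ gives
$$u_m\circ(m+\mu)=m\,u_{m-1}\circ A_B\qquad(m\geq1).$$
Choose a Hermitian norm for which the grading is orthogonal. Then $m(m+\mu)^{-1}$ has norm at most one, so $\|u_m\|\leq\|A_B\|^m\|u_0\|$. Thus $u(t)=\sum u_mt^m$ converges near $0$, and it satisfies the linear equation
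$$t\,u'(t)\circ(1-tA_B)=u(t)\circ(tA_B-\mu).$$
The value of $u(t)$ on the class $1$ is $G_B(t)$, and both claims follow.
\end{proof}

\section{Pseudo-effective cones}
\subsection{Fano manifolds}
Let $X$ be Fano. The slice $\Pi=\{\beta\in\Mov(X)\mid c_1(\beta)=1\}$ is compact and convex. We denote its support function by
$$h(B)=\max_{\beta\in\Pi}B\cdot\beta,\qquad B\in H^2(X;\RR).$$

\begin{theorem}\label{thm:main}
Let $X$ be a Fano manifold. There are constants $0<c\leq C$ such that for every $B\in H^2(X;\RR)$, the number $T(B)$ is an eigenvalue of $A_B$ and
\begin{equation}\label{bounds}
c\,e^{h(B)}\leq T(B)\leq C\,e^{h(B)}.
\end{equation}
Hence a class $D$ is pseudo-effective if and only if $T(-sD)$ stays bounded as $s\to+\infty$.
\end{theorem}

\begin{theorem}\label{thm:inv}
If $\Psi:X\to X'$ is a symplectic deformation equivalence between Fano manifolds, then $\Psi^*\Eff(X')=\Eff(X)$.
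\end{theorem}

\begin{theorem}\label{thm:rays}
Let $X$ be a Fano manifold and $b=\dim H^{even}(X;\CC)$. Then $\Mov(X)$ is spanned by finitely many integral classes $\gamma$ with $0<c_1(\gamma)\leq b$.
\end{theorem}

\begin{remark}
The cone was known to be rational polyhedral by \cite{BCHM}. The content of Theorem \ref{thm:rays} is the explicit bound, which is attained by $\PP^n$. Our proof does not use the minimal model program.
\end{remark}

The proofs rest on two statements, which hold without the Fano assumption. To state the first, call a class $\beta$ \emph{efficient} if $c_1(\beta')<c_1(\beta)$ for every free class $\beta'\neq\beta$ such that $\beta-\beta'$ is effective. On a Fano manifold every class is efficient.

\begin{prop}\label{prop:desc}
Let $X$ be a projective manifold, $H$ a very ample class, and $\beta$ a class with $d=c_1(\beta)\geq2$.
\begin{enumerate}
\item If $P_\beta\neq0$, there is a free class $\beta'$ such that $\beta-\beta'$ is effective and $c_1(\beta')\geq d$.
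\item If $\beta$ is free and efficient, then $P_\beta\geq(H\cdot\beta)^{1-d}$.
\end{enumerate}
\end{prop}

For an ample real class $L$, the \emph{Fujita invariant} is
$$a(X,L)=\min\{t\geq0\mid K_X+tL\in\Eff(X)\}.$$
For $\ell>0$, let $m_L(\ell)$ be the maximum of $c_1(\beta)$ over the free classes $\beta$ with $L\cdot\beta\leq\ell$. We set $m_L(\ell)=0$ if there is no such class.

\begin{theorem}\label{thm:free}
Let $X$ be a projective manifold of dimension $n$ and $L$ an ample real class. Then for every $\ell>0$,
$$a(X,L)\,\ell-(n+1)\ \leq\ m_L(\ell)\ \leq\ a(X,L)\,\ell.$$
\end{theorem}

We postpone the proofs of these two statements to the next section and first derive their consequences.

\begin{cor}\label{cor:cone}
Let $X$ be a Fano manifold. A class $D\in H^2(X;\RR)$ is pseudo-effective if and only if $D\cdot R\geq0$ for all free rational curves $R$. Equivalently, $\Mov(X)$ is the closure of the cone spanned by the free classes. Every rational class in the interior of $\Mov(X)$ has a positive multiple which is free.
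\end{cor}
\begin{proof}
Free classes are movable by (F2). Suppose that $D$ is not pseudo-effective, and twist the monotone class to $L=c_1+\epsilon D$, which is ample for small $\epsilon>0$. As $K_X+L=\epsilon D$, we have $a(X,L)>1$. By Theorem \ref{thm:free}, $m_L(\ell)>\ell$ for large $\ell$. So some free class has $c_1(\beta)>L\cdot\beta$, that is, $D\cdot\beta<0$. This proves the first claim, and the second is its dual.

A convex cone contains the interior of its closure. Thus a rational interior class is a non-negative combination of free classes, and the coefficients may be taken rational. Now apply (F3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:desc}, $P_\beta$ vanishes unless $\beta$ is free, and it is positive if $\beta$ is free. So for real $B$ the coefficients of $G_B$ are sums of non-negative terms. Each class which occurs is movable and satisfies $B\cdot\beta\leq c_1(\beta)h(B)$. Hence $T(B)\leq T(0)e^{h(B)}$, and $T(0)$ is finite by Lemma \ref{lem:ode}.

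For the lower bound, fix a very ample $H$ and a constant $C_1$ such that $C_1c_1-H$ is ample. For a free class $\beta$ with $d=c_1(\beta)$, Proposition \ref{prop:desc} and $d!\geq(d/e)^d$ give
$$d!\,P_\beta\geq d!\,(C_1d)^{-d}\geq c^{\,d},\qquad c=(eC_1)^{-1}.$$
Applying this to all multiples of $\beta$, we get $T(B)\geq c\,e^{B\cdot\beta/d}$. By Corollary \ref{cor:cone}, the supremum of $B\cdot\beta/c_1(\beta)$ over the free classes is $h(B)$. This proves (\ref{bounds}). The criterion for pseudo-effectivity follows, since $D\in\Eff(X)$ if and only if $h(-D)\leq0$.

By Pringsheim's theorem, $t_0=1/T(B)$ is a singular point of $G_B$. We can approach $t_0$ by a path inside the disc of convergence which avoids the finitely many zeros of $t\det(1-tA_B)$ in that disc. If $t_0$ were not such a zero, Lemma \ref{lem:ode} would extend $G_B$ across $t_0$. Hence $T(B)$ is an eigenvalue of $A_B$.
\end{proof}

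\begin{proof}[Proof of Theorem \ref{thm:inv}]
Lemma \ref{lem:inv} applies with $L=c_1$. So $\Psi$ identifies the series $G_B$, and hence the functions $T(B)$, of $X$ and $X'$. By Theorem \ref{thm:main} it identifies the two cones.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rays}]
The grading of the quantum product gives $A_{B+sc_1}=e^se^{-s\mu}A_Be^{s\mu}$. Therefore
$$\det(\lambda-A_B)=\sum_{\beta\in I}\chi_\beta\,e^{B\cdot\beta}\lambda^{b-c_1(\beta)},$$
where $I$ is a finite set of integral classes with $0\leq c_1(\beta)\leq b$, and the constants $\chi_\beta$ are non-zero.

Fix a real $B$, replace it by $sB$ and put $\lambda=T(sB)$, so that the sum vanishes. By (\ref{bounds}), as $s\to+\infty$ the absolute value of the term $\beta$ stays within constant factors of
$$\exp\Big(s\big(B\cdot\beta+(b-c_1(\beta))h(B)\big)\Big).$$
Hence the largest exponent is attained by two different classes in $I$. Their difference $\gamma\neq0$ satisfies $B\cdot\gamma=c_1(\gamma)h(B)$, and we may choose its sign so that $0\leq c_1(\gamma)\leq b$.

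Thus $H^2(X;\RR)$ is covered by finitely many closed sets
$$V_\gamma=\{B\mid B\cdot\gamma=c_1(\gamma)h(B)\}.$$
Those with non-empty interior still cover it, since their union is closed and dense. For such a set $c_1(\gamma)\neq0$. Then $\gamma/c_1(\gamma)$ is the gradient of the support function $h$ on an open set, so it belongs to $\Pi$. It follows that $h(B)$ is the maximum of $B\cdot\gamma/c_1(\gamma)$ over these $\gamma$. Hence $\Pi$ is the convex hull of the points $\gamma/c_1(\gamma)$.
\end{proof}

\subsection{General projective manifolds}
Without the Fano assumption the pseudo-effective cone is not a symplectic invariant (see the last section). But the point at which an adjoint class enters it is.

\begin{theorem}\label{thm:general}
Let $X$ be a projective manifold and $L$ an ample real class. Then
\begin{equation}\label{fujita}
a(X,L)=\sup\Big\{\frac{c_1(\beta)}{L\cdot\beta}\ \Big|\ P_\beta\neq0\Big\},
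\end{equation}
where the supremum of the empty set is $0$. Hence, if $\Psi:X\to X'$ is a symplectic deformation equivalence and both $L'$ and $L=\Psi^*L'$ are ample, then $a(X,L)=a(X',L')$.
\end{theorem}
\begin{proof}
Write $a=a(X,L)$. If $P_\beta\neq0$, take $\beta'$ as in Proposition \ref{prop:desc}(1). Since $\beta'$ is movable,
$$c_1(\beta)\leq c_1(\beta')\leq a\,L\cdot\beta'\leq a\,L\cdot\beta.$$

For the other inequality we may assume $a>0$. For large $\ell$ we have $m_L(\ell)>0$. Among the free classes with $L\cdot\beta\leq\ell$ and $c_1(\beta)=m_L(\ell)$, choose one with the smallest $L\cdot\beta$. It is efficient, because a free class of smaller $L$-degree has $c_1<m_L(\ell)$. So $P_\beta>0$, and $c_1(\beta)/L\cdot\beta\geq a-(n+1)/\ell$ by Theorem \ref{thm:free}. Letting $\ell\to\infty$ proves (\ref{fujita}). The last claim follows from Lemma \ref{lem:inv}.
\end{proof}

\section{Counting and constructing rational curves}
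In the first half of this section we prove Proposition \ref{prop:desc}, and in the second half Theorem \ref{thm:free}. Both proofs record a curve by the points where it meets the coordinate hyperplanes, and both use the same dimension count. Namely, a branch attached to a rational curve adds a parameter to these points only if it is attached over the open set $U$ of (F1). In that case the branch contains a free curve, whose degree pays for the parameter.

\subsection{Computation from the component through the marked point}
We prove Proposition \ref{prop:desc}. We may assume that $\beta$ is effective. Embed $X$ in $\PP^N$ by $H$, and put $\delta=H\cdot\beta$. Choose $U$ as in (F1) for the curves of $H$-degree at most $\delta$, and fix $x\in U$. If $\beta$ is free, we take $x$ on a free curve of class $\beta$, as (F2) allows. Choose coordinates with $x=(1:\cdots:1)$.

Let $\CM$ be the stack of one-pointed genus zero stable maps $(\Sigma,p,f)$ of class $\beta$ with $f(p)=x$. It carries a virtual class of dimension $d-2$, and
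$$P_\beta=\int_{[\CM]^{vir}}\psi^{d-2},\qquad\psi=c_1(\CL),$$
where $\CL$ is the cotangent line at $p$. Let $\CM^\circ\subset\CM$ be the open substack where $\Sigma$ is smooth. Its points are free curves. By (F2) it is smooth of dimension $d-2$, and the virtual class restricts to its fundamental class.

Given a point of $\CM$, let $\Sigma_0$ be the component containing $p$, with a coordinate $w$ such that $w(p)=\infty$. Write
$$R=f|_{\Sigma_0}=(R_0:\cdots:R_N),$$
where the $R_j$ are monic polynomials of degree $H\cdot R$ with no common zero. The map $R$ may be constant. The rest of $\Sigma$ consists of trees $\Sigma_1,\dots,\Sigma_s$ attached at points $w_1,\dots,w_s$. By stability their $H$-degrees $\delta_i$ are positive. Define monic polynomials of degree $\delta$ by
$$Q_j(w)=R_j(w)\prod_{i=1}^s(w-w_i)^{\delta_i}.$$
In a family, the linear system $|p|$ contracts $\Sigma$ onto $\Sigma_0$. So locally on the base, $(w,f)$ is a family of stable maps to $\PP^1\times\PP^N$ of bidegree $(1,\delta)$. The polynomials $Q_j$ depend algebraically on such a stable map, by the Main Lemma of \cite{G1} (see also \cite[Lemma 2.6]{LLY}).

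Translate $w$ so that the roots of $Q_0$ add up to zero. Then $w$ is unique up to scale, and the coefficient of $w^{\delta-k}$ in $Q_j$ is a section of $\CL^k$, for $1\leq k\leq\delta$. These sections have no common zero. Indeed, if all $Q_j$ equal $w^\delta$, then $R$ is constant and $s=1$, which contradicts stability. We obtain a morphism to a weighted projective stack,
$$\Phi:\CM\to\CW,\qquad\Phi^*\CO(1)=\CL.$$

We now estimate the dimension of the image. Let $s'$ be the number of indices $i$ with $R(w_i)\in U$. For each such $i$, the tree $\Sigma_i$ has a non-constant component through $R(w_i)$, and this component is free. The map $R$ is free or constant, since it passes through $x$. Let $\beta'$ be the sum of the classes of $R$ and of these $s'$ components. Then $\beta'$ is zero or free, $\beta-\beta'$ is effective, and
\begin{equation}\label{count}
c_1(\beta')\geq c_1(R)+2s'.
\end{equation}
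Divide $\CM$ into finitely many strata according to the class of $R$, the degrees $\delta_i$, and the set of $i$ with $R(w_i)\in U$. On a stratum, $R$ depends on at most $c_1(R)$ parameters. The points $w_i$ with $R(w_i)\notin U$ lie in the finite set $R^{-1}(X\setminus U)$. So the tuples $(Q_j)$ depend on at most $c_1(R)+s'$ parameters. The affine group of the $w$-line acts on them with finite stabilizers. Hence the image of the stratum in $\CW$ has dimension at most
\begin{equation}\label{dim}
c_1(R)+s'-2.
\end{equation}

If $P_\beta\neq0$, the image of $\Phi$ has dimension at least $d-2$. Then $c_1(R)+s'\geq d$ on some stratum, and (\ref{count}) proves (1).

Suppose now that $\beta$ is free and efficient, and consider a stratum with $s\geq1$. If $\beta'\neq\beta$, then $c_1(R)+s'\leq c_1(\beta')\leq d-1$. If $\beta'=\beta$, then $s'=s\geq1$, and $c_1(R)+s'\leq d-1$ by (\ref{count}). By (\ref{dim}), the image of $\CM\setminus\CM^\circ$ has dimension at most $d-3$, so $\psi^{d-2}$ vanishes on every cycle supported there. Therefore
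$$P_\beta=\sum_Z\int_{\overline Z}\psi^{d-2},$$
where $Z$ runs over the components of $\CM^\circ$. There is at least one, by the choice of $x$.

It remains to bound one term. We have $Z=[Y/\CC^*]$, where $Y$ is an irreducible variety of dimension $d-1$ consisting of parametrized maps $R$ with the translation normalized as above. Such a map is determined by the polynomials $Q_j$. Hence some $d-1$ of their coefficients, say $y_1,\dots,y_{d-1}$, are algebraically independent on $Y$. Let $k_1,\dots,k_{d-1}\leq\delta$ be their weights, and let $\kappa=\delta!$.

The sections $y_i^{\kappa/k_i}$ of $\CL^\kappa$ define a dominant rational map $\overline Z\dashrightarrow\PP^{d-2}$. It is the composition of two maps. The first is a representable dominant map to the weighted projective stack with weights $k_i$, and has degree at least one. The second has degree $\kappa^{d-2}/\prod k_i$. These sections span a subsystem of a base point free system, so the degree of the composition is at most $\int_{\overline Z}(\kappa\psi)^{d-2}$. Hence
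$$\int_{\overline Z}\psi^{d-2}\geq\frac1{k_1\cdots k_{d-1}}\geq\delta^{1-d}.$$
This proves (2), and the proposition.

\subsection{Bend-and-break with large bubbles}
The main step towards Theorem \ref{thm:free} is the following lemma, which holds in any characteristic.

\begin{lemma}\label{lem:break}
Let $X\subset\PP^N$ be a smooth projective variety of dimension $n$ over an algebraically closed field, and let $L$ be a positive real combination of ample line bundles. Let $U\subset X$ be an open set disjoint from the coordinate hyperplanes $H_0,\dots,H_N$. Let $\ell>0$, and let $m\geq0$ be an integer. We assume
\begin{enumerate}
\item[(a)] Every rational curve $R$ with $L\cdot R\leq\ell$ which meets $U$ is free and has $c_1(R)\geq2$.
\item[(b)] If finitely many such curves have total $L$-degree at most $\ell$, then their total anticanonical degree is at most $m$.
\end{enumerate}
Let $f:C\to X$ be a non-constant morphism from a smooth projective curve of genus $g$, whose image meets $U$. If $r\geq1$ is an integer with
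$$r(m+n+1)\leq c_1(f)+n(1-g),$$
then $L\cdot f>r\ell$.
\end{lemma}

\begin{proof}
\emph{Step 1: a family of configurations.}
Choose distinct points $t_1,\dots,t_r\in f^{-1}(U)$, and put $x_i=f(t_i)$. By \cite[II.1.7]{K1}, the scheme of morphisms $F:C\to X$ with $F(t_i)=x_i$ for all $i$ has an irreducible component $V$ through $f$ with
$$\dim V\geq c_1(f)+n(1-g)-nr\geq r(m+1).$$
For $F\in V$, each $F^*H_j$ is an effective divisor of degree $\delta=\deg f^*\CO(1)$ which avoids the $t_i$. Put $M=(N+1)\delta$. By ordering the points of these divisors, we get an irreducible variety $Z$, finite and surjective over $V$, with morphisms
$$z_1,\dots,z_M:Z\to C\setminus\{t_1,\dots,t_r\}$$
such that each $F^*H_j$ is the sum of a fixed block of $\delta$ of the $z_\alpha$. The map $F$ is determined by the divisors $F^*H_j$ and the value $F(t_1)$. So $(z_\alpha):Z\to C^M$ is quasi-finite. In particular $M\geq m+1$.

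For each $i$, choose a rational function $u_i$ on $C$ whose only pole is at $t_i$, of order $\nu_i\geq1$. Then
$$\varphi_i=\big(u_i(z_1),\dots,u_i(z_M)\big):Z\to\AF^M\subset\PP^M$$
is quasi-finite. Let $\overline Z\subset(\PP^M)^r$ be the closure of the image of $(\varphi_1,\dots,\varphi_r)$. Its dimension is $\dim V$.

\emph{Step 2: the configurations of small bubbles.}
Let $\Omega_i\subset\AF^M$ be the set of $(w_1,\dots,w_M)$ for which there are a morphism $R:\PP^1\to X$, possibly constant, and a finite set $S\subset\AF^1$ with
\begin{gather*}
R(\infty)=x_i,\qquad L\cdot R\leq\ell,\qquad c_1(R)+|S|\leq m,\\
w_\alpha\in\{0\}\cup S\cup R^{-1}(X\setminus U)\quad\text{for all }\alpha.
\end{gather*}
The maps $R$ form a scheme of finite type. By (a), its tangent space $H^0(R^*TX(-1))$ at $R$ has dimension $c_1(R)$. The set $R^{-1}(X\setminus U)$ is finite, because $x_i\in U$. Hence $\Omega_i$ is constructible of dimension at most $m$. It is also invariant under scaling.

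So the points $(w_1^{\nu_i}:\cdots:w_M^{\nu_i})$ with $0\neq(w_\alpha)\in\Omega_i$ form a set of dimension at most $m-1$ in the hyperplane at infinity $\PP^{M-1}\subset\PP^M$. We choose a linear subspace $\Lambda_i\subset\PP^{M-1}$ of codimension $m$ which misses this set. It is the intersection of $m+1$ hyperplanes of $\PP^M$.

\emph{Step 3: $\overline Z$ meets $\Lambda_1\times\cdots\times\Lambda_r$.}
Let $\eta_i$ be the hyperplane class of the $i$-th factor. We claim that every monomial of degree $\dim\overline Z$ in the $\eta_i$ is positive on $\overline Z$.

Let $Z^\circ\subset\overline Z$ be a dense open set contained in the image of $Z$. All $r$ projections are quasi-finite on $Z^\circ$. Let $Y\subset\overline Z$ be a subvariety of positive dimension which meets $Z^\circ$. Its $i$-th projection is not a point, so a general hyperplane from the $i$-th factor cuts out a non-zero effective divisor on $Y$. This hyperplane contains no component of $Y\setminus Z^\circ$, so every component of the divisor meets $Z^\circ$. The claim follows by induction.

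Since $\dim\overline Z\geq r(m+1)$, some such monomial is divisible by $\prod_i\eta_i^{m+1}$. Hence there is a point $\zeta\in\overline Z\cap(\Lambda_1\times\cdots\times\Lambda_r)$.

\emph{Step 4: the degeneration.}
Choose a curve in $\overline Z$ through $\zeta$ which meets $Z^\circ$, and lift it to $Z$. This gives the local ring $\CO$ of a point on a smooth curve, with uniformizer $\pi$ and fraction field $K$, and a $K$-point of $Z$ whose image specializes to $\zeta$. We thus have a morphism $F:C_K\to X$ and sections $z_\alpha$ of $C\times\Spec\CO$.

Fix $i$, and let $\tau$ be a local parameter of $C$ at $t_i$. As $\Lambda_i$ lies at infinity, some $z_\alpha$ specializes to $t_i$. Let $\sigma\geq1$ be the largest valuation of $\tau(z_\alpha)$ among these $\alpha$. Blow up $C\times\Spec\CO$ successively $\sigma$ times, each time at the point where the constant section $t_i$ meets the special fiber. The last exceptional curve $\Gamma_i$ has the coordinate $w=\pi^\sigma/\tau$. It meets the section $t_i$ at $w=\infty$, and the rest of the special fiber at $w=0$.

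Let $w_\alpha$ be the reduction of $\pi^\sigma/\tau(z_\alpha)$ if $z_\alpha$ specializes to $t_i$, and let $w_\alpha=0$ otherwise. The $w_\alpha$ are finite and not all zero. No section $z_\alpha$ passes through $\infty\in\Gamma_i$, and if $w_\alpha\neq0$ then $z_\alpha$ meets $\Gamma_i$ at $w_\alpha$. The reduction of $\pi^{\sigma\nu_i}u_i(z_\alpha)$ is $w_\alpha^{\nu_i}$ times a non-zero constant independent of $\alpha$. So the $i$-th component of $\zeta$ is $(w_1^{\nu_i}:\cdots:w_M^{\nu_i})$. By the choice of $\Lambda_i$,
\begin{equation}\label{notin}
(w_1,\dots,w_M)\notin\Omega_i.
\end{equation}

Perform these blow-ups for all $i$, and call the resulting surface $\mathcal S$. Resolve the indeterminacy of $F:\mathcal S\dashrightarrow X$ by further blow-ups of points. Let $\ell_i$ be the sum of the $L$-degrees of the components of the special fiber which lie over $t_i$. The whole special fiber has $L$-degree $L\cdot f$, so $\sum\ell_i\leq L\cdot f$. It suffices to prove that $\ell_i>\ell$ for each $i$.

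\emph{Step 5: each bubble is large.}
Suppose that $\ell_i\leq\ell$. Let $R:\Gamma_i\to X$ be the morphism induced by $F$.

We first check that $R(\infty)=x_i$. Let $y$ be the pull-back under $F$ of a ratio of two homogeneous coordinates. The horizontal part of its divisor is supported on the sections $z_\alpha$, which miss $\infty\in\Gamma_i$. So near this point $y$ is a unit times a power of $\pi$. Along the section $t_i$ the function $y$ is a non-zero constant, so that power is zero. Thus $F$ is regular at $\infty$, and $R(\infty)=x_i$.

Let $S$ be the set of indeterminacy points $w\in\Gamma_i\setminus\{0,\infty\}$ of $F$ on $\mathcal S$ with $R(w)\in U$. The exceptional tree over $w\in S$ is connected, it is not contracted to a point of $X$, and its image contains $R(w)$. So it has a component which gives a rational curve through $R(w)$. These $|S|$ curves and $R$ all meet $U$, and their total $L$-degree is at most $\ell$. By (a) and (b), we get $c_1(R)+2|S|\leq m$.

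Finally, let $w_\alpha\neq0$. If $F$ is regular at $w_\alpha\in\Gamma_i$, then $R(w_\alpha)$ is the specialization of $F(z_\alpha)$. It lies on a coordinate hyperplane, hence outside $U$. If $F$ is not regular there, then $w_\alpha\in S$ or $R(w_\alpha)\notin U$. Therefore $(w_\alpha)\in\Omega_i$, which contradicts (\ref{notin}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Write $a=a(X,L)$ and $m=m_L(\ell)$. The upper bound holds because $K_X+aL$ is pseudo-effective and free classes are movable.

For the lower bound we may assume $a>0$. Write $L$ as a positive real combination of ample line bundles, and embed $X$ in $\PP^N$ so that no coordinate hyperplane contains it. Take $U$ as in (F1) for the curves with $L\cdot R\leq\ell$, and shrink it to avoid these hyperplanes. Let $0<t<a$. By \cite{BDPP} there is a covering family of curves on which $K_X+tL$ is negative. Normalizing a member which meets $U$, we obtain $f:C\to X$ with $c_1(f)>t\,L\cdot f$.

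Spread out $X$, the embedding, the line bundles, $U$, $C$ and $f$ over a finitely generated subring $A\subset\CC$. After localizing $A$, we may assume that $X$ and $C$ are smooth with geometrically connected fibers, that the line bundles are relatively ample, and that $f$ meets $U$ in each fiber.

The rational curves of $L$-degree at most $\ell$ form a scheme of finite type over $A$. On it, the pair $(L\cdot R,c_1(R))$ is locally constant, while freeness and meeting $U$ are open conditions. By Chevalley's theorem, after localizing $A$ again, the following holds in every geometric fiber. Each such curve which meets $U$ is free, and it has the same pair of degrees as some free curve on the complex manifold $X$. By (F2), (F3) and the definition of $m$, conditions (a) and (b) of Lemma \ref{lem:break} hold in every geometric fiber.

Pass to a geometric fiber of characteristic $p>0$, and compose $f$ with the $e$-th iterate of the Frobenius morphism. This multiplies all degrees by $p^e$ and does not change the genus $g$ of the source. For large $e$, Lemma \ref{lem:break} gives
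$$p^e\,L\cdot f>\ell\left\lfloor\frac{p^ec_1(f)+n(1-g)}{m+n+1}\right\rfloor.$$
Dividing by $p^e$ and letting $e\to\infty$, we obtain
$$(m+n+1)\,L\cdot f\geq\ell\,c_1(f)>\ell\,t\,L\cdot f.$$
Hence $m+n+1>t\ell$ for all $t<a$, which proves the theorem.
\end{proof}

\section{Examples}
We first return to the Hirzebruch surface $F_1$ studied in \cite{C}, which shows why $T(B)$ cannot be replaced by the largest eigenvalue. Then we discuss the sharpness of the statements.

\subsection{The Hirzebruch surface $F_1$}
The ray generators are
$$v_1=(-1,-1),\quad v_2=(1,0),\quad v_3=(1,1),\quad v_4=(0,1),$$
and a curve class is a relation $\sum d_jv_j=0$. The movable cone is given by $d_j\geq0$. It is spanned by the fiber $F=(1,0,1,0)$ and the line $H=(1,1,0,1)$, of anticanonical degrees $2$ and $3$. The solution $(2,1,1,1)$ used in \cite{C} is the interior class $F+H$. By \cite{G2}, $P_\beta=1/\prod d_j!$ on this cone, and $P_\beta=0$ outside it. We have
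$$h(B)=\max\Big(\frac{B\cdot F}2,\frac{B\cdot H}3\Big).$$

Let $E=H-F$ be the exceptional curve, and put $q_E=e^{B\cdot E}$, $q_F=e^{B\cdot F}$. The toric presentation of quantum cohomology gives
$$\det(\lambda-A_B)=\lambda^4+q_E\lambda^3-8q_F\lambda^2-36q_Eq_F\lambda+16q_F^2-27q_E^2q_F.$$
When $q_E^2\ll q_F$, the roots are close to $\pm2q_F^{1/2}$. When $q_E^2\gg q_F$, three roots are close to the cube roots of $27q_Eq_F=27e^{B\cdot H}$. These are the two growth rates in (\ref{bounds}). In the second regime the fourth root is close to $-q_E$ and is much larger. So the spectral radius detects the class $E$, which is not movable.

\subsection{Non-Fano examples and sharpness}
The surface $F_2$ is symplectic deformation equivalent to $\PP^1\times\PP^1$. Let $F$ and $F'$ be the two rulings of the latter, where $F$ corresponds to the fiber of $F_2$. The class $F'-F$ of the negative section is effective on $F_2$, but it is not pseudo-effective on $\PP^1\times\PP^1$. So Theorem \ref{thm:inv} needs both manifolds to be Fano.

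On $F_2$ we have $P_{F'}=1$, although $F'$ is not a free class. This agrees with Proposition \ref{prop:desc}(1), with $\beta'=F$. The classes ample on both surfaces are those with $0<L\cdot F<L\cdot F'$. For them both Fujita invariants equal $2/(L\cdot F)$, as Theorem \ref{thm:general} predicts.

Finally, let $X=\PP^n$ and let $L$ be the hyperplane class. Then $a(X,L)=n+1$ and $m_L(\ell)=(n+1)\lfloor\ell\rfloor$. Letting $\ell$ approach an integer from below, we see that the constant $n+1$ in Theorem \ref{thm:free} cannot be improved.

\end{document}
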